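\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\ts}{{2^{\#}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Global wellposedness and scattering for the energy-critical nonlinear Schr\"odinger equations of fourth order in all dimensions $d\geq5$}
\author{Claude}
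\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $iu_t+\Delta^2u+\mu|u|^{\frac8{d-4}}u=0$ in dimensions $d\geq5$, for data in $\dot H^2$ with no symmetry. In the defocusing case $\mu=1$ we show that every solution is global and scatters, which settles the remaining dimensions $d=5,6,7$. In the focusing case $\mu=-1$ we obtain the same conclusion, in every dimension $d\geq5$, when the energy and the kinetic energy of the data are below those of the ground state.
\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
&iu_t+\Delta^2u+\mu F(u)=0 \quad\text{in }\R\times\R^d,\\
&u(0)=u_0\in\dot H^2(\R^d),
\end{aligned}\right.
\end{equation}
where $d\geq5$, $F(u)=|u|^{p-1}u$ and $p=\frac{d+4}{d-4}$. The equation is defocusing for $\mu=1$ and focusing for $\mu=-1$. Put $\ts=p+1=\frac{2d}{d-4}$. The conserved energy is
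\[
E(f)=\frac12K(f)+\mu\frac{d-4}{2d}V(f),\qquad K(f)=\int|\Delta f|^2dx,\qquad V(f)=\int|f|^{\ts}dx,
\]
and $K$ is called the kinetic energy. The problem is energy-critical because the map $u\mapsto N^{\frac{d-4}2}u(N^4t,Nx)$ sends solutions to solutions of the same energy.

\begin{definition}[Solutions]
A solution on an interval $I$ is a function $u\in C(I;\dot H^2)$ such that
\[
S_J(u):=\int_J\int_{\R^d}|u(t,x)|^{\frac{2(d+4)}{d-4}}dx\,dt=\|F(u)\|^2_{L^2_{t,x}(J\times\R^d)}
\]
is finite for compact $J\subset I$, and
\[
u(t)=e^{i(t-t_0)\Delta^2}u(t_0)+i\mu\int_{t_0}^te^{i(t-s)\Delta^2}F(u(s))\,ds\qquad(t,t_0\in I).
\]
A global solution scatters if $e^{-it\Delta^2}u(t)$ converges in $\dot H^2$ as $t\to+\infty$ and as $t\to-\infty$.
\end{definition}

The following conjecture is stated by C. Miao, G. Xu and L. Zhao in \cite{MXZ2}.

\begin{conjecture}\label{conj}
For $d\geq5$ and $\mu=1$, every maximal-lifespan solution of \eqref{eq} is global and satisfies $S_\R(u)\leq C(E(u))<\infty$.
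\end{conjecture}

B. Pausader \cite{Pa1} proved it for radial data. For general data it was proved for $d\geq9$ in \cite{MXZ2}, and for $d=8$ by Pausader \cite{Pa2}, whose method also applies to $d>8$. To our knowledge the cases $d=5,6,7$ have stayed open; see the recent account in \cite{IKN}. We prove the conjecture in full.

\begin{theorem}\label{thm:def}
Let $d\geq5$ and $\mu=1$. For every $u_0\in\dot H^2(\R^d)$ the solution of \eqref{eq} is global, scatters, and satisfies $S_\R(u)\leq C(d,E(u_0))<\infty$.
\end{theorem}

The focusing equation has the stationary solution
\[
W(x)=\big(d(d-4)(d^2-4)\big)^{\frac{d-4}8}(1+|x|^2)^{-\frac{d-4}2},
\]
called the ground state. Scattering below $W$ is known for radial data, by Miao, Xu and Zhao \cite{MXZ1} and by Pausader \cite{Pa3}. Our method removes the symmetry assumption here too.

\begin{theorem}\label{thm:foc}
Let $d\geq5$ and $\mu=-1$. If $u_0\in\dot H^2(\R^d)$ satisfies
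\begin{equation}\label{below}
E(u_0)<E(W),\qquad \|\Delta u_0\|_2<\|\Delta W\|_2,
\end{equation}
then the solution of \eqref{eq} is global, scatters, and satisfies $S_\R(u)\leq C(d,E(u_0))<\infty$.
\end{theorem}

\begin{remark}
The threshold is optimal, since $W$ does not scatter. The radial theorem of \cite{MXZ1} holds under the weaker assumption $\sup_t\|\Delta u(t)\|_2<\|\Delta W\|_2$. We do not prove that variant for general data: the energy condition in \eqref{below} is needed in Lemma \ref{lem:trans}.
\end{remark}

These problems are modelled on the energy-critical Schr\"odinger equation of second order. In the defocusing case, J. Bourgain \cite{Bo} treated radial data in dimensions three and four. General data were handled by J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao \cite{CKSTT}, E. Ryckman and M. Visan \cite{RV}, and M. Visan \cite{Vi}, using frequency-localized interaction Morawetz estimates. For the focusing case, C. E. Kenig and F. Merle \cite{KM} introduced the concentration compactness and rigidity method and applied it to radial data. R. Killip and M. Visan \cite{KV} treated general data for $d\geq5$ by showing that a minimal counterexample has finite mass. Dimension four is due to B. Dodson \cite{Do}, and dimension three is treated in the recent preprint of Q. Su and Z. Zhao \cite{SZ}.

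We also argue by means of a minimal counterexample. To treat both signs together, let $\cR=\dot H^2$ if $\mu=1$, and let $\cR$ be the set of functions satisfying \eqref{below} if $\mu=-1$.

\begin{definition}[Symmetry group]
We denote by $G$ the group of isometries of $\dot H^2$ of the form
\[
[g_{x_0,N}f](x)=N^{\frac{d-4}2}f(N(x-x_0)),\qquad x_0\in\R^d,\ N>0.
\]
\end{definition}

\begin{definition}[Almost periodic solutions]
A solution $u$ on $I$ is almost periodic if there are a compact set $\cK\subset\dot H^2\setminus\{0\}$ and functions $x:I\to\R^d$, $N:I\to(0,\infty)$ such that $u(t)\in g_{x(t),N(t)}\cK$ for all $t\in I$.
\end{definition}

\begin{theorem}[Reduction to almost periodic solutions]\label{thm:red}
Suppose that Theorem \ref{thm:def} or Theorem \ref{thm:foc} fails. Then, for the corresponding $d$ and $\mu$, there is a global almost periodic solution with $\cK\subset\cR\setminus\{0\}$ and $N(t)\geq1$ for all $t\in\R$. It is of one of the following two types.
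\begin{enumerate}
\item[\rm I.] {\rm(Low-to-high frequency cascade.)} $\limsup_{t\to+\infty}N(t)=\limsup_{t\to-\infty}N(t)=\infty$.
\item[\rm II.] {\rm(Soliton-like solution.)} $N(t)$ is bounded on a half-line.
\end{enumerate}
\end{theorem}

For $d\geq9$, the argument of \cite{MXZ2}, which follows \cite{KV}, shows by a double Duhamel formula that such a solution has finite mass. In lower dimensions this formula gives only $\|P_Nu\|_2\lesssim N^{\frac d2-4-\eps}$ at low frequencies. Up to the $\eps$, this is the behaviour of $W$, which is itself almost periodic. So no argument that ignores both the sign and the threshold can do better. For $d=5,6,7$ this bound does not even give finite momentum.

The main new step is to insert a Morawetz estimate into the double Duhamel formula. A frequency-localized estimate of Lin--Strauss type \cite{LiS} bounds the fraction of time that the solution can spend in any large ball. That fraction appears as a factor in the double Duhamel formula and improves the low-frequency decay, which in turn improves the Morawetz estimate. Repeating this, we reach $u\in L^\infty_t\dot H^s_x$ for some $s<\frac12$. The Morawetz estimate without frequency cutoff then excludes both types of solution, in the spirit of \cite{KM2}. No interaction Morawetz estimate is used.

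For $\mu=-1$ the potential term of the Morawetz identity has the unfavourable sign. However, the Hessian of $|x|$ is a multiple of the projection onto a hyperplane, so the identity only involves virial functionals in $d-1$ directions, and these are positive below the ground state. Such virial identities were used by Pausader \cite{Pa4} for the defocusing beam equation. Their positivity in focusing problems was shown by T. Inui and K. Nishimura \cite{IN}, and by T. Inui, K. Komada and K. Nishimura \cite{IKN} for energy-subcritical fourth-order equations. Lemma \ref{lem:trans} is the critical counterpart of their result. For the second-order equation, Su and Zhao \cite{SZ} combine a directional Sobolev inequality with freezing the Hessian of the weight on the concentration region. Proposition \ref{prop:coer} is of the same kind.

Section 2 fixes notation and collects the linear and local theory. Theorem \ref{thm:red} is proved in Section 3, and the double Duhamel formula in Section 4. Section 5 contains the Morawetz estimates, and Section 6 the additional regularity. The cascade is ruled out in Section 7 and the soliton in Section 8.

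\section{Notations and preliminaries}

We write $A\lesssim B$ for $A\leq CB$. Constants may depend on $d$ and on fixed exponents; from Section 4 on they may also depend on the solution $u$ and the set $\cK$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\langle f,h\rangle=\re\int f\bar h\,dx$, and we sum over repeated indices. The operators $P_{\leq N}$, $P_{>N}=1-P_{\leq N}$ and $P_N=P_{\leq N}-P_{\leq N/2}$ are the usual Littlewood--Paley multipliers, with real radial symbols. Sums over $N$ are dyadic.

We shall often use the following elementary fact:
\begin{equation}\label{weak}
\text{if $\{f_n\}$ is precompact in $\dot H^2$ and $|x_n|+|\log N_n|\to\infty$, then $g_{x_n,N_n}f_n\rightharpoonup0$.}
\end{equation}

\begin{lemma}[Dispersive estimates, cf.\ \cite{BKS}]\label{lem:disp}
The convolution kernel $k_N(t,x)$ of $e^{it\Delta^2}P_N$, or of $e^{it\Delta^2}P_N^2$, satisfies
\begin{equation}\label{kernel}
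|k_N(t,x)|\lesssim N^d\langle N^4t\rangle^{-\frac d2}\Big(1+\frac{N|x|}{\langle N^4t\rangle}\Big)^{-d-1}.
\end{equation}
For $1\leq r\leq2\leq q\leq\infty$, let $\alpha=\frac d4(\frac1r-\frac1q)$ and $\gamma=d\min\{\frac1r-\frac12,\frac12-\frac1q\}$. Then
\begin{equation}\label{dispN}
\|e^{it\Delta^2}P_Nf\|_q\lesssim N^{4\alpha}\langle N^4t\rangle^{-\gamma}\|f\|_r.
\end{equation}
If moreover $1<r<2<q<\infty$ and $\alpha<\gamma$, then
\begin{equation}\label{disp}
\|e^{it\Delta^2}f\|_q\lesssim|t|^{-\alpha}\|f\|_r.
\end{equation}
\end{lemma}

\begin{proof}
Scale to $N=1$. The Hessian of $|\xi|^4$ is nondegenerate for $\xi\neq0$, so stationary phase gives $|k_1|\lesssim\langle t\rangle^{-d/2}$. For $|x|\gg\langle t\rangle$, integration by parts gives decay faster than any power of $|x|$. This proves \eqref{kernel}. Interpolation with the $L^2$ bound gives \eqref{dispN} when $r=q'$, and Bernstein's inequality gives the other cases. Summing over $N$ gives \eqref{disp}.
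\end{proof}

The next two results are due to Pausader \cite{Pa1}; see also \cite[Section 1]{MXZ1} and \cite[Section 3]{Pa2}. They hold for both signs.

\begin{lemma}[Strichartz estimates]\label{lem:str}
If $iu_t+\Delta^2u=h$ on $I\ni t_0$, $2\leq q\leq\infty$ and $\frac4q+\frac dr=\frac d2$, then
\[
\|\Delta u\|_{L^q_tL^r_x(I\times\R^d)}\lesssim\|\Delta u(t_0)\|_2+\|\nabla h\|_{L^2_tL_x^{\frac{2d}{d+2}}(I\times\R^d)}.
\]
\end{lemma}

\begin{lemma}[Local theory]\label{lem:lwp}
Each $f\in\dot H^2$ is the value at $t=0$ of a unique maximal-lifespan solution $u_f$. Its lifespan $I_f$ is open, its energy is conserved, and $\nabla F(u_f)\in L^2_tL^{2d/(d+2)}_x$ on compact subintervals of $I_f$. In addition:
\begin{enumerate}
\item[\rm(i)] If $f_n\to f$ in $\dot H^2$ and $J\subset I_f$ is compact, then $J\subset I_{f_n}$ for large $n$, and $u_{f_n}\to u_f$ in $C(J;\dot H^2)$.
\item[\rm(ii)] If $S_{I_f\cap[0,\infty)}(u_f)<\infty$, then $\sup I_f=\infty$ and $e^{-it\Delta^2}u_f(t)$ converges in $\dot H^2$ as $t\to\infty$.
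\item[\rm(iii)] For each $\phi\in\dot H^2$ there is a solution $v$, defined for large $t$, with $\|v(t)-e^{it\Delta^2}\phi\|_{\dot H^2}\to0$ as $t\to\infty$.
\end{enumerate}
The analogues of {\rm(ii)} and {\rm(iii)} hold for negative times.
\end{lemma}

For perturbation arguments we use spaces without derivatives, as T. Kato \cite{Ka} did for the second-order equation. Let
\[
q_X=\frac{8(d+1)}{d-4},\quad r_X=\frac{2(d+1)}{d-4},\quad X(I)=L^{q_X}_tL^{r_X}_x(I\times\R^d),\quad Y(I)=L^{q_X/p}_tL^{r_X/p}_x(I\times\R^d),
\]
and let $\cD h(t)=i\mu\int_0^te^{i(t-s)\Delta^2}h(s)\,ds$. Then, with $\vartheta=\frac{d+4}{4(d+1)}$,
\begin{equation}\label{X}
\|e^{it\Delta^2}f\|_X\lesssim\|f\|_{\dot H^2},\qquad
\|v\|_X\leq\|v\|_{L^{2p}_{t,x}}^\vartheta\|v\|_{L^\infty_tL^{\ts}_x}^{1-\vartheta},\qquad
\|\cD h\|_X\lesssim\|h\|_Y.
\end{equation}
The first bound follows from Lemma \ref{lem:str} and Sobolev embedding, and the second is H\"older's inequality. For the third, apply \eqref{disp} with $(r,q)=(r_X/p,r_X)$, for which $\alpha=\frac d{d+1}<\gamma=\frac{3d}{2(d+1)}$, and then the Hardy--Littlewood--Sobolev inequality in time.

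\begin{lemma}\label{lem:XS}
If $u$ is a solution on $I\ni0$ with $\|u(0)\|_{\dot H^2}+\|u\|_{X(I)}\leq L$, then $S_I(u)\leq C(L)$.
\end{lemma}

\begin{proof}
Let $\frac1q=\frac12-\frac1{d+1}$ and $\frac1r=\frac{d+2}{2d}-\frac4{d+1}$. Then $\frac1r>0$ and $\frac4q+\frac dr=\frac d2-1$. On a compact interval $J\subset I$ containing $t_0$, Lemma \ref{lem:str} and the Sobolev and H\"older inequalities give
\[
\|\Delta u\|_{L^\infty_tL^2_x}+\|\nabla u\|_{L^q_tL^r_x}+\|u\|_{L^{2p}_{t,x}}\lesssim\|\Delta u(t_0)\|_2+\|u\|_{X(J)}^{p-1}\|\nabla u\|_{L^q_tL^r_x}.
\]
These norms are finite by Lemmas \ref{lem:str} and \ref{lem:lwp}. Divide $I$ into $O_L(1)$ intervals on which the $X$ norm is small, and iterate.
\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
Let $I\ni0$ be an interval, $f\in\dot H^2$ and $\|\tilde u\|_{X(I)}\leq L$. If
\[
\eps:=\|\tilde u-e^{it\Delta^2}f-\cD F(\tilde u)\|_{X(I)}
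\]
is small enough in terms of $L$, then $I\subset I_f$ and $\|u_f-\tilde u\|_{X(I)}\leq C(L)\eps$.
\end{lemma}

\begin{proof}
It is enough to consider positive times. For $t\in I\cap I_f$, the difference $z=u_f-\tilde u$ satisfies
\[
\|z\|_{X([0,t])}\leq\eps+C\big\||\tilde u|^{p-1}z\big\|_{Y([0,t])}+C\|z\|^p_{X([0,t])}
\]
by \eqref{X}. Choose $O_L(1)$ consecutive intervals $[t_{k-1},t_k]$ on which $C\|\tilde u\|_X^{p-1}\leq\frac12$. For $t\in[t_{k-1},t_k]$ the middle term is at most $CL^{p-1}\|z\|_{X([0,t_{k-1}])}+\frac12\|z\|_{X([0,t])}$. Induction on $k$ and continuity in $t$ give the estimate on $I\cap I_f$. Lemma \ref{lem:XS} and Lemma \ref{lem:lwp}(ii) then give $I\subset I_f$.
\end{proof}

Finally, $W$ is an extremizer for the Sobolev inequality \cite{Lieb}; see also \cite[Section 3]{MXZ1}. Since $K(W)=V(W)$, this means that
\begin{equation}\label{sob}
\big(V(f)/K(W)\big)^{d-4}\leq\big(K(f)/K(W)\big)^d\qquad(f\in\dot H^2).
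\end{equation}
For $\mu=-1$ we have $E(W)=\frac2dK(W)$. By \eqref{sob}, $K(f)\leq K(W)$ implies $V(f)\leq K(f)$. Therefore
\begin{equation}\label{trap}
E(f)\geq\tfrac2dK(f)\qquad\text{if $\mu=1$, or if $\mu=-1$ and $K(f)\leq K(W)$.}
\end{equation}
Let $E_*=\infty$ for $\mu=1$, and $E_*=E(W)$ for $\mu=-1$. By \eqref{trap} and energy conservation, $\cR$ is invariant under the flow, and $\{f\in\cR:E(f)\leq E_0\}$ is closed and bounded for $E_0<E_*$.

\section{Reduction to almost periodic solutions}

In this section we prove Theorem \ref{thm:red}. The method is the one of \cite{KM,KTV,KV}, which was adapted to \eqref{eq} in \cite{MXZ1,Pa2}. We give the proof because the focusing reduction in \cite{MXZ1} minimizes the kinetic energy, whereas we need a counterexample that satisfies \eqref{below}.

\begin{lemma}[Profile decomposition, {\cite[Theorem 5.1]{MXZ1}, \cite[Section 5]{Pa2}}]\label{lem:prof}
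Let $\{f_n\}$ be bounded in $\dot H^2$. Along a subsequence, for every $J\geq1$,
\[
f_n=\sum_{j\leq J}\psi_n^j+w_n^J,\qquad\psi_n^j=g_{x_n^j,N_n^j}e^{it_n^j\Delta^2}\phi^j,\qquad\phi^j\in\dot H^2,
\]
where for each $j$ either $t_n^j\equiv0$ or $t_n^j\to\pm\infty$, and the following hold.
\begin{enumerate}
\item[\rm(i)] $\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta^2}w_n^J\|_{L^{2p}_{t,x}}=0$.
\item[\rm(ii)] For $j\neq k$, as $n\to\infty$,
\[
\Big|\log\frac{N_n^j}{N_n^k}\Big|+N_n^jN_n^k|x_n^j-x_n^k|^2+(N_n^jN_n^k)^2\Big|\frac{t_n^j}{(N_n^j)^4}-\frac{t_n^k}{(N_n^k)^4}\Big|\to\infty.
\]
\item[\rm(iii)] For each $J$ and for $\Phi=K$ or $\Phi=V$, we have $\Phi(f_n)=\sum_{j\leq J}\Phi(\psi_n^j)+\Phi(w_n^J)+o(1)$.
\end{enumerate}
\end{lemma}

As usual, the decoupling of $V$ comes from the Brezis--Lieb lemma when $t_n^j\equiv0$, and from $V(\psi_n^j)\to0$ otherwise.

Define
\[
\Lambda(E_0)=\sup\{\|u_f\|_{X(I_f)}:f\in\cR,\ E(f)\leq E_0\},\qquad E_c=\sup\{E_0<E_*:\Lambda(E_0)<\infty\}.
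\]
Lemma \ref{lem:stab} with $\tilde u=0$ shows that $\Lambda(E_0)^2\lesssim E_0$ for small $E_0$, so $E_c>0$. If $E_c=E_*$, the main theorems follow from Lemmas \ref{lem:XS} and \ref{lem:lwp}. We therefore assume $E_c<E_*$. Write $I_f^\pm=I_f\cap\{\pm t\geq0\}$.

\begin{proposition}[Compactness modulo $G$]\label{prop:PS}
Let $f_n\in\cR$ satisfy $\limsup E(f_n)\leq E_c$, and suppose that $\|u_{f_n}\|_{X(I_{f_n}^\pm)}\to\infty$ for both signs, infinite values being allowed. Then there are $g_n\in G$ such that a subsequence of $g_nf_n$ converges in $\dot H^2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:prof} and put $E^j=\lim_nE(\psi_n^j)$. We have $\limsup K(f_n)\leq\frac d2E_c$, which is less than $K(W)$ when $\mu=-1$. By (iii), the bound \eqref{trap} applies to each term of the decomposition for large $n$. Hence
\begin{equation}\label{decoup}
E^j\geq\tfrac2dK(\phi^j),\qquad\sum_{j\leq J}E^j+\tfrac2d\limsup_{n\to\infty}K(w_n^J)\leq E_c.
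\end{equation}

Suppose that $E^j<E_c$ for every $j$. Let $v^j$ be the maximal-lifespan solution with $v^j(t_n^j)-e^{it_n^j\Delta^2}\phi^j\to0$ in $\dot H^2$, which is given by Lemma \ref{lem:lwp}. It takes values in $\cR$ and has energy $E^j$, so it is global and belongs to $X(\R)$. By \eqref{decoup} and the small data bound, $\sum_j\|v^j\|_X^2<\infty$. Set
\[
v_n^j(t)=g_{x_n^j,N_n^j}v^j\big((N_n^j)^4t+t_n^j\big),\qquad\tilde u_n^J=\sum_{j\leq J}v_n^j+e^{it\Delta^2}w_n^J.
\]
Approximate $v^j$ in $X$ by continuous functions of compact support. Then (ii) gives
\[
\|v_n^jv_n^k\|_{L^{q_X/2}_tL^{r_X/2}_x}+\big\||v_n^j||v_n^k|^{p-1}\big\|_Y\to0\qquad(j\neq k).
\]
The first limit shows that $\limsup_n\|\sum_{j\leq J}v_n^j\|_X^2\leq\sum_j\|v^j\|_X^2$. Thus $\limsup_n\|\tilde u_n^J\|_X$ is bounded independently of $J$. The second limit shows that $\sum_{j\leq J}F(v_n^j)-F(\sum_{j\leq J}v_n^j)\to0$ in $Y$. By (i) and \eqref{X}, $\lim_J\limsup_n\|e^{it\Delta^2}w_n^J\|_X=0$. Consequently
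\[
\tilde u_n^J-e^{it\Delta^2}f_n-\cD F(\tilde u_n^J)=e^{it\Delta^2}\sum_{j\leq J}\big(v_n^j(0)-\psi_n^j\big)+\cD\Big(\sum_{j\leq J}F(v_n^j)-F(\tilde u_n^J)\Big)
\]
is arbitrarily small in $X(\R)$ when first $J$ and then $n$ is large. Lemma \ref{lem:stab} now bounds $u_{f_n}$ in $X(\R)$, contrary to the hypothesis.

So $E^j=E_c$ for some $j$, and \eqref{decoup} gives $f_n-\psi_n^j\to0$ in $\dot H^2$. If $t_n^j\to\pm\infty$, then $\|e^{it\Delta^2}f_n\|_{X(\{\pm t\geq0\})}\to0$. Lemma \ref{lem:stab} with $\tilde u=0$ then gives another contradiction. Hence $t_n^j\equiv0$, which proves the proposition.
\end{proof}

Consider the set
\[
\cB=\{f\in\cR:\ E(f)\leq E_c,\ \|u_f\|_{X(I_f^+)}=\|u_f\|_{X(I_f^-)}=\infty\}.
\]
It is invariant under $G$ and under the flow, and $0\notin\cB$. By Lemma \ref{lem:stab}, the norm $\|u_f\|_{X(I_f^\pm)}$ is bounded near any $f$ at which it is finite, so $\cB$ is closed. It is also nonempty. To see this, take solutions on compact intervals, with values in $\cR$ and energy at most $E_c+\frac1n$, whose $X$ norms tend to infinity. Translate time so that the norms on both sides of $t=0$ are equal. The limit given by Proposition \ref{prop:PS} then belongs to $\cB$.

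The function $m(f)=\sup_{g\in G}|\int(gf)e^{-|x|^2}dx|$ is continuous, $G$-invariant, and positive for $f\neq0$. By Proposition \ref{prop:PS} it has a positive infimum $m_0$ on $\cB$. Put
\[
\cK=\Big\{f\in\cB:\Big|\int fe^{-|x|^2}dx\Big|\geq\frac{m_0}2\Big\}.
\]
Then $\cB=G\cK$. A sequence in $\cK$ has a subsequence that converges modulo $G$, and by \eqref{weak} the group elements involved stay in a compact set. So $\cK$ is compact, and $u_f$ is almost periodic for every $f\in\cB$.

\begin{proposition}[No finite time blow up]\label{prop:global}
For every $f\in\cB$ the solution $u_f$ is global.
\end{proposition}

\begin{proof}
Let $u=u_f$, and suppose for instance that $T=\sup I_f<\infty$. By Lemma \ref{lem:lwp}(i), the solutions with data in $\cK$ exist on a common interval around $0$. Scaling gives $N(t)^4\gtrsim(T-t)^{-1}$, so $u(t)\rightharpoonup0$ as $t\to T$ by \eqref{weak}. Hence
\[
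P_{\leq M}u(t)=-i\mu\int_t^Te^{i(t-s)\Delta^2}P_{\leq M}F(u(s))\,ds.
\]
Since $F(u)$ is bounded in $L^{2d/(d+4)}_x$, Bernstein's inequality gives $\|u(t)\|_2\lesssim(T-t)M^2+M^{-2}$ for all $M>0$. Thus $\|u(t)\|_2\lesssim(T-t)^{1/2}$. In particular $u\in L^\infty_{t,\rm loc}H^2_x$ and $u_t\in L^\infty_{t,\rm loc}H^{-2}_x$, so $\frac d{dt}\|u\|_2^2=2\langle u_t,u\rangle=0$. This forces $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Fix a solution $u$ with data in $\cB$, and write $u(t)=g(t)f_t$ with $g(t)=g_{x(t),N(t)}$ and $f_t\in\cK$. Then
\begin{equation}\label{resc}
u_{f_t}(\tau)=g(t)^{-1}u\big(t+N(t)^{-4}\tau\big).
\end{equation}
We claim that for every $n$ there is $t_n$ such that $N(t)\geq\frac12N(t_n)$ whenever $|t-t_n|\leq nN(t_n)^{-4}$.

If this fails for some $n$, there is a sequence $s_k$ with $N(s_{k+1})<\frac12N(s_k)$ and $|s_{k+1}-s_k|\leq nN(s_k)^{-4}$. Summing a geometric series shows that $\tau_k=(s_0-s_k)N(s_k)^4$ satisfies $|\tau_k|\leq n$. By \eqref{resc} and \eqref{weak},
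\[
u_{f_{s_k}}(\tau_k)=g(s_k)^{-1}u(s_0)\rightharpoonup0.
\]
But $\{u_f(\tau):f\in\cK,\ |\tau|\leq n\}$ is a compact subset of $\cB$, by Proposition \ref{prop:global} and Lemma \ref{lem:lwp}(i). This contradiction proves the claim.

Pass to a subsequence with $f_{t_n}\to f\in\cK$. By \eqref{resc}, for each $\tau$ the nonzero function $u_f(\tau)$ is a strong limit of functions $g_{y_n,N_n}h_n$ with $h_n\in\cK$ and $N_n\geq\frac12$. By \eqref{weak} the parameters stay in a compact set. Hence $u_f(\tau)\in g_{y,N}\cK$ for some $y$ and some $N\geq\frac12$. The solution $2^{\frac{d-4}2}u_f(16t,2x)$ has the required properties, and it is clearly of type I or of type II.
\end{proof}

\section{Double Duhamel formula}

From now on, $u$ and $\cK$ are as in Theorem \ref{thm:red}. Then $u$ is bounded in $\dot H^2$, and compactness gives
\begin{equation}\label{low}
\sup_{t\in\R}\|P_{\leq\eta N(t)}u(t)\|_{\dot H^2}\to0\quad\text{as }\eta\to0.
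\end{equation}
The next lemma is standard; see \cite{TVZ,KV,MXZ2}.

\begin{lemma}[Double Duhamel formula]\label{lem:duh}
For every $t\in\R$ and for either sign,
\begin{equation}\label{duh}
u(t)=-i\mu\lim_{T\to\pm\infty}\int_t^Te^{i(t-s)\Delta^2}F(u(s))\,ds\qquad\text{weakly in }\dot H^2.
\end{equation}
Consequently,
\begin{equation}\label{dd}
\|P_Nu(0)\|_2^2\leq\int_0^\infty\int_{-\infty}^0\big|\langle e^{i(s-t)\Delta^2}P_N^2F(u(t)),F(u(s))\rangle\big|\,ds\,dt,
\end{equation}
and the same holds for every time translate of $u$.
\end{lemma}

\begin{proof}
Let $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $\eps>0$. Approximate $\cK$ to within $\eps$ by finitely many functions in $C_c^\infty$. Since $N(T)\geq1$, we can write $u(T)=u_1+u_2$ with $\|u_1\|_1\leq C_\eps$ and $\|u_2\|_{\dot H^2}\leq\eps$. Thus
\[
|\langle e^{-iT\Delta^2}u(T),\psi\rangle|\leq C_\eps\|e^{iT\Delta^2}\psi\|_\infty+\eps\|\psi\|_{\dot H^{-2}}.
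\]
By \eqref{dispN}, $e^{-iT\Delta^2}u(T)\rightharpoonup0$ as $|T|\to\infty$, and \eqref{duh} follows. For \eqref{dd}, use \eqref{duh} with one sign in each factor of $\langle P_Nu(0),P_Nu(0)\rangle$, and take the two limits one after the other.
\end{proof}

\section{Morawetz estimates}

For $\rho>0$ and $y\in\R^d$ we use the weight
\[
a(x)=(\rho^2+|x-y|^2)^{1/2}.
\]
All constants in this section are independent of $\rho$ and $y$. We have $|\nabla^ka|\lesssim_ka^{1-k}$ and $\frac{d-1}a\leq\Delta a\leq\frac da$. Moreover,
\begin{equation}\label{avg}
a(x)=\int_{\R^d}|x-z|\,d\nu(z),\qquad d\nu(z)=c_d\,\rho^{-d}\Big\langle\frac{z-y}\rho\Big\rangle^{-2d-1}dz,\qquad c_d>0.
\end{equation}
Indeed, the inverse stereographic projection $\pi:\R^d\to S^d$ satisfies $|\pi(x)-\pi(z)|=2|x-z|/(\langle x\rangle\langle z\rangle)$ and has Jacobian $2^d\langle z\rangle^{-2d}$. Hence
\[
\int|x-z|\langle z\rangle^{-2d-1}dz=2^{-d-1}\langle x\rangle\int_{S^d}|\pi(x)-\zeta|\,d\zeta,
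\]
and the last integral does not depend on $x$.

Let $A=\nabla a\cdot\nabla+\frac12\Delta a$, which is antisymmetric, and let $\cM_a(f)=\langle iAf,f\rangle$. Multiplication by $\nabla a$ is bounded on $L^2$ and, by Hardy's inequality, on $\dot H^1$. It is therefore bounded on $\dot H^{1/2}$, and so
\begin{equation}\label{Mbound}
|\cM_a(f)|\lesssim\|f\|_{\dot H^{1/2}}^2.
\end{equation}

We compute the commutator with $\Delta^2$ as in \cite{BL}. Write $a_{jk}=\partial_j\partial_ka$ and
\[
C_a=[-\Delta,A]=-2\partial_ja_{jk}\partial_k-\tfrac12\Delta^2a.
\]
Then $[\Delta^2,A]=-\Delta C_a-C_a\Delta=-2\partial_lC_a\partial_l-C_{\Delta a}$. The quadratic form of this operator is
\begin{equation}\label{L}
\cL_a(f)=\re\int\Big(4a_{jk}\,\partial_j\partial_lf\,\overline{\partial_k\partial_lf}-\Delta^2a\,|\nabla f|^2-2(\Delta a)_{jk}\,\partial_jf\,\overline{\partial_kf}+\tfrac12\Delta^3a\,|f|^2\Big)dx.
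\end{equation}
It is continuous on $\dot H^2$ by Hardy's inequalities. If $f\in\dot H^2$ and $F(f)\nabla\bar f\in L^1$, then $|f|^{\ts}\in W^{1,1}$, and integration by parts gives
\begin{equation}\label{pot}
2\langle Af,F(f)\rangle=\frac4d\int\Delta a\,|f|^{\ts}dx.
\end{equation}
The formal time derivative of $\cM_a(u)$ is thus $\cJ_a(u)$, where
\[
\cJ_a(f)=\cL_a(f)+\frac{4\mu}d\int\Delta a\,|f|^{\ts}dx.
\]

The positivity of $\cL_a$ goes back to S. Levandosky and W. Strauss \cite{LeS}; see also \cite{Pa1}. We need a form of it that controls the potential term.

\begin{lemma}\label{lem:small}
For all $f\in\dot H^2$,
\[
\int\Delta a\,|f|^{\ts}dx\lesssim\|\Delta f\|_2^{p-1}\cL_a(f).
\]
In particular $\cL_a(f)\geq0$.
\end{lemma}

\begin{proof}
By density we may take $f\in C_c^\infty$. Write $x=r\omega$ with $r=|x|$, and let $\nabla^\perp=\nabla-\omega\partial_r$, acting on each component of a vector. We have
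\[
\nabla^2r=\frac{I-\omega\otimes\omega}r,\qquad\nabla^2\Delta r=(d-1)\frac{3\omega\otimes\omega-I}{r^3},\qquad\Delta^2r=-\frac{(d-1)(d-3)}{r^3}.
\]
Since $r^{-3}$ is superharmonic for $d\geq5$, the distribution $\Delta^3r$ is nonnegative. By \eqref{avg} and \eqref{L}, it follows that $\cL_a(f)\geq\int\cL^0(f(\cdot+z))\,d\nu(z)$, where
\[
\cL^0(f)=\int\Big(\frac4r|\nabla^\perp\nabla f|^2+\frac{d-1}{r^3}\big[(d-1)|\nabla f|^2-6|\partial_rf|^2\big]\Big)dx.
\]
Also $\Delta a(x)=(d-1)\int|x-z|^{-1}d\nu(z)$. It therefore suffices to prove
\begin{align}
\cL^0(f)&\gtrsim Q(f):=\int\Big(\frac{|\nabla^\perp\nabla f|^2}r+\frac{|\nabla f|^2}{r^3}\Big)dx,\label{LQ}\\
\int\frac{|f|^{\ts}}r\,dx&\lesssim\|\Delta f\|_2^{p-1}Q(f).\label{VQ}
\end{align}

\emph{Proof of \eqref{LQ}.} Fix $r$ and put $Z(\omega)=\nabla f(r\omega)$. With norms taken in $L^2(S^{d-1})$, the integral over the sphere of the integrand of $\cL^0$ is $r^{-3}B$, where
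\[
B=4\|\nabla_SZ\|^2+(d-1)\big[(d-1)\|Z\|^2-6\|Z\cdot\omega\|^2\big].
\]
Write $Z=Z_0+Z_1+Z_2$, with $Z_0$ constant, $Z_1$ odd, and $Z_2$ even with mean zero. The first two positive eigenvalues of the spherical Laplacian are $d-1$ and $2d$, so
\[
\|\nabla_SZ\|^2\geq(d-1)\|Z_1\|^2+2d\|Z_2\|^2.
\]
By parity,
\[
\|Z\cdot\omega\|^2=\|Z_1\cdot\omega\|^2+\|(Z_0+Z_2)\cdot\omega\|^2\leq\|Z_1\|^2+\tfrac2d\|Z_0\|^2+2\|Z_2\|^2.
\]
For $d\geq5$ we conclude that
\[
\frac B{d-1}\geq\Big(d-1-\frac{12}d\Big)\|Z_0\|^2+(d-3)\|Z_1\|^2+\Big(d-5+\frac8{d-1}\Big)\|Z_2\|^2\geq\|Z\|^2.
\]
Since also $4\|\nabla_SZ\|^2\leq B+6(d-1)\|Z\|^2\leq7B$, we obtain \eqref{LQ}.

\emph{Proof of \eqref{VQ}.} Let $m=\frac{2d}{d-2}$. Rescaling each variable separately in the Sobolev inequality gives $\|h\|_m\lesssim\prod_{l=1}^d\|\partial_lh\|_2^{1/d}$. Let $\Omega_j=\{2^j\leq r<2^{j+1}\}$ and $\Omega_j^*=\{2^{j-1}<r<2^{j+2}\}$, and put
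\[
k_j=\int_{\Omega_j^*}\big(|\nabla^2f|^2+r^{-2}|\nabla f|^2\big)dx,\qquad
\ell_j=\int_{\Omega_j^*}\big(|\nabla^\perp\nabla f|^2+r^{-2}|\nabla f|^2\big)dx\leq k_j.
\]
Cover $\Omega_0$ by finitely many polar coordinate charts in $\Omega_0^*$, and apply the preceding inequality to $\nabla f$ times a partition of unity. In each chart, $d-1$ of the coordinate derivatives are angular. After scaling, this gives
\[
\|\nabla f\|_{L^m(\Omega_j)}^2\lesssim k_j^{1/d}\ell_j^{1-1/d}\leq k_j^{4/d}\ell_j^{1-4/d}.
\]
Let $\delta=1/\ts$, so that $2\delta=1-\frac4d$. Since $(\delta+1)m<d$, the weighted Hardy inequality gives $\|r^{-\delta-1}f\|_m\lesssim\|r^{-\delta}\nabla f\|_m$. Together with Sobolev embedding and $m\geq2$, this yields
\[
\|r^{-\delta}f\|_{\ts}^2\lesssim\|r^{-\delta}\nabla f\|_m^2\lesssim\sum_jk_j^{4/d}(2^{-j}\ell_j)^{1-4/d}\lesssim\|\Delta f\|_2^{8/d}Q(f)^{1-4/d}.
\]
In the last step we used H\"older's inequality and $\sum_jk_j\lesssim\|\Delta f\|_2^2$. Raising to the power $\frac d{d-4}$ gives \eqref{VQ}.
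\end{proof}

For a unit vector $\omega$, define the transverse virial functional
\[
\Gamma_\omega(f)=K_\omega^\perp(f)+\mu\frac{d-1}dV(f),\qquad K^\perp_\omega(f)=\int|\xi|^2\big(|\xi|^2-(\xi\cdot\omega)^2\big)|\hat f(\xi)|^2d\xi,
\]
where the Fourier transform is unitary. It is invariant under $G$.

\begin{lemma}[cf.\ \cite{IKN,SZ}]\label{lem:trans}
If $f\in\cR\setminus\{0\}$, then $\Gamma_\omega(f)>0$ for every $\omega$.
\end{lemma}

\begin{proof}
Only the case $\mu=-1$ needs proof, and we may take $\omega=e_1$. Suppose $\Gamma_\omega(f)\leq0$. Then $\Gamma_\omega(sf)=0$ for some $s\in(0,1]$. Since $V(f)\leq K(f)$, the energy $E(sf)$ is nondecreasing for $s\in[0,1]$. So we may assume that $\Gamma_\omega(f)=0$. Define positive numbers $b_1,b_2$ by
\[
b_1K(W)=d\big(K(f)-K^\perp_\omega(f)\big),\qquad b_2K(W)=\tfrac d{d-1}K^\perp_\omega(f)=V(f).
\]
Let $f_\lambda(x)=f(\lambda x_1,x')$. The inequality $(\lambda^2\xi_1^2+|\xi'|^2)^2\leq|\xi|^2(\lambda^4\xi_1^2+|\xi'|^2)$ gives
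\[
\frac{K(f_\lambda)}{K(W)}\leq\frac{\lambda^4b_1+(d-1)b_2}{d\lambda},\qquad\text{while}\qquad\frac{V(f_\lambda)}{K(W)}=\frac{b_2}\lambda.
\]
Choose $\lambda^4=b_2/b_1$. Then \eqref{sob} gives $b_2/\lambda\geq1$, that is, $b_1b_2^3\geq1$. By the inequality between arithmetic and geometric means,
\[
E(f)=\frac{b_1+3b_2}{2d}K(W)\geq\frac2dK(W)=E(W).
\]
This contradicts $f\in\cR$.
\end{proof}

\begin{proposition}[Coercivity]\label{prop:coer}
There are $\eps_0,\rho_0>0$, depending on $\cK$, with the following property. If $\rho\geq\rho_0$ and $\|v-g_{x_0,N}f\|_{\dot H^2}\leq\eps_0$ for some $f\in\cK$, $x_0\in\R^d$ and $N\geq1$, then
\[
\cJ_a(v)\gtrsim\int\frac{|v|^{\ts}}a\,dx.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:trans} and compactness, $\Gamma_\omega(f)\geq2c_0>0$ for all $f\in\cK$ and all $\omega$. Let $\eps_0$ be small. Approximate $\cK$ to within $\eps_0$ by finitely many smooth functions supported in a ball $B(0,R)$, where $R=R(\eps_0)$. Then $v=v_1+v_2$, where $v_1$ is supported in $B(x_0,R)$ and
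\[
\|v_1\|_{\dot H^2}\lesssim1,\qquad\inf_\omega\Gamma_\omega(v_1)\geq c_0,\qquad\|v_2\|_{\dot H^2}\leq2\eps_0.
\]
The implicit constants in the rest of this proof do not depend on $\eps_0$ or $R$.

Put $a_0=a(x_0)\geq\rho$ and assume $\rho\geq2R$. On $B(x_0,R)$ we have $a\sim a_0$ and
\begin{equation}\label{freeze}
|\nabla^2a(x)-\nabla^2a(x_0)|+|x-x_0|^2|\nabla^4a(x)|+|x-x_0|^4|\nabla^6a(x)|\lesssim\frac R{\rho a_0}.
\end{equation}
By \eqref{avg},
\[
\nabla^2a(x_0)=\int\frac{I-\omega_z\otimes\omega_z}{|x_0-z|}\,d\nu(z),\qquad\omega_z=\frac{x_0-z}{|x_0-z|},\qquad\int\frac{d\nu(z)}{|x_0-z|}=\frac{\Delta a(x_0)}{d-1}\geq\frac1{a_0}.
\]
Using \eqref{freeze} and Hardy's inequalities centered at $x_0$, we obtain
\[
\cJ_a(v_1)=4\int\frac{\Gamma_{\omega_z}(v_1)}{|x_0-z|}\,d\nu(z)+O\Big(\frac R{\rho a_0}\Big)\geq\frac{4c_0-CR/\rho}{a_0}.
\]

The integrand of $\cJ_a(v)-\cJ_a(v_1)-\cJ_a(v_2)$ is supported in $B(x_0,R)$. Its quadratic part is bilinear in $(v_1,v_2)$, and its potential part is $O\big(a_0^{-1}(|v_1|^p|v_2|+|v_1||v_2|^p)\big)$. By \eqref{freeze} and the Hardy and Sobolev inequalities,
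\[
|\cJ_a(v)-\cJ_a(v_1)-\cJ_a(v_2)|\leq C\eps_0/a_0.
\]
Finally, Lemma \ref{lem:small} gives $\cJ_a(v_2)\geq\int\Delta a\,|v_2|^{\ts}dx$ when $\eps_0$ is small. Fix first $\eps_0$ small and then $\rho_0\gg R$. We get
\[
\cJ_a(v)\geq\frac{c_0}{a_0}+\int\frac{|v_2|^{\ts}}a\,dx\gtrsim\int\frac{|v_1|^{\ts}+|v_2|^{\ts}}a\,dx\gtrsim\int\frac{|v|^{\ts}}a\,dx.\qedhere
\]
\end{proof}

We now apply this to $u$. As in \cite{CKSTT}, we remove the low frequencies to make the boundary terms finite.

\begin{proposition}[Morawetz estimates]\label{prop:mor}
Let $\rho\geq\rho_0$, $y\in\R^d$ and $I=[t_1,t_2]$.
\begin{enumerate}
\item[\rm(i)] If $u\in L^\infty_t\dot H^{1/2}_x$, then
\begin{equation}\label{mor1}
\int_I\int\frac{|u|^{\ts}}{\rho+|x-y|}\,dx\,dt\lesssim\|u(t_1)\|^2_{\dot H^{1/2}}+\|u(t_2)\|^2_{\dot H^{1/2}}.
\end{equation}
\item[\rm(ii)] Suppose that $u\in L^\infty_tL^p_x$, and that $\|P_Nu\|_{L^\infty_tL^2_x}\lesssim N^{-\beta}$ for $N\leq1$, where $\frac12<\beta<2$. Then there is $M_0=M_0(u)>0$ such that, for $0<M\leq M_0$,
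\begin{equation}\label{mor2}
\int_I\int\frac{|u|^{\ts}}{\rho+|x-y|}\,dx\,dt\lesssim M^{1-2\beta}+|I|\,(M+\rho^{-1})M^{\frac d2-\beta}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v=P_{>M}u$ and $w=P_{\leq M}u$. Then $v\in C_tH^2_x$, and $iv_t+\Delta^2v+\mu P_{>M}F(u)=0$. The definition of a solution gives $F(u)\in L^2_{t,x}(I\times\R^d)$. We have the identity
\begin{equation}\label{ident}
\cM_a(v(t_2))-\cM_a(v(t_1))=\int_I\Big(\cL_a(v)+2\mu\langle Av,P_{>M}F(u)\rangle\Big)dt.
\end{equation}
To justify it, differentiate $\cM_a(P_{\leq L}v)$ and let $L\to\infty$. Each term converges, because $P_{\leq L}v\to v$ in $C(I;H^2)$ and $P_{\leq L}F(u)\to F(u)$ in $L^2_{t,x}$.

(i) As $M\to0$, $v\to u$ in $L^\infty_t(\dot H^1\cap\dot H^2)$, by the hypothesis and \eqref{low}. Hardy's inequality then gives $Av\to Au$ in $L^\infty_tL^2_x$. Also $P_{>M}F(u)\to F(u)$ in $L^2_{t,x}$. By \eqref{pot}, the right side of \eqref{ident} tends to $\int_I\cJ_a(u)\,dt$. Now apply \eqref{Mbound} and Proposition \ref{prop:coer}.

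(ii) By \eqref{low} and $N(t)\geq1$, we can choose $M_0\leq1$ so that $\|w\|_{L^\infty_t\dot H^2_x}\leq\eps_0$ for $M\leq M_0$. Proposition \ref{prop:coer} then applies to $v(t)$. The hypotheses and Bernstein's inequality give, uniformly in time,
\begin{gather*}
\|v\|_2\lesssim M^{-\beta},\qquad\|v\|^2_{\dot H^{1/2}}\lesssim M^{1-2\beta},\qquad\|v\|_p+\|F(u)\|_1\lesssim1,\\
\|w\|_\infty+M^{-1}\|\nabla w\|_\infty\lesssim M^{\frac d2-\beta},\qquad\|AP_{\leq M}F(u)\|_2\lesssim(M+\rho^{-1})M^{\frac d2}.
\end{gather*}
For almost every $t$ we have $F(u)\in L^1\cap L^2$ and $\nabla u\in L^2+L^\infty$, so \eqref{pot} applies to $u(t)$. Since $A$ is antisymmetric,
\[
2\langle Av,P_{>M}F(u)\rangle=\frac4d\int\Delta a\,|u|^{\ts}dx-2\langle Aw,F(u)\rangle+2\langle v,AP_{\leq M}F(u)\rangle.
\]
By the bounds above, each of the last two terms is $O\big((M+\rho^{-1})M^{\frac d2-\beta}\big)$. Furthermore,
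\begin{equation}\label{uv}
\int\frac{\big||u|^{\ts}-|v|^{\ts}\big|}a\,dx\lesssim\rho^{-1}\|w\|_\infty\big(\|u\|_p^p+\|v\|_p^p\big)\lesssim\rho^{-1}M^{\frac d2-\beta}.
\end{equation}
Thus the integrand in \eqref{ident} equals $\cJ_a(v)+O\big((M+\rho^{-1})M^{\frac d2-\beta}\big)$. Proposition \ref{prop:coer}, \eqref{Mbound} and \eqref{uv} now give \eqref{mor2}.
\end{proof}

\section{Additional regularity}

\begin{theorem}[Regularity below $\dot H^{1/2}$]\label{thm:reg}
Let $d\geq5$ and let $u$ be as in Theorem \ref{thm:red}. Then $u\in L^\infty_t\dot H^s_x(\R\times\R^d)$ for some $s<\frac12$.
\end{theorem}

We measure the low frequencies by
\[
\beta_*=\inf\Big\{\beta\in\R:\ \sup_{N\leq1}N^\beta\|P_Nu\|_{L^\infty_tL^2_x}<\infty\Big\}.
\]
Since $u\in L^\infty_t\dot H^2_x$, we have $u\in L^\infty_t\dot H^s_x$ whenever $\beta_*<s\leq2$. So we must show that $\beta_*<\frac12$.

The first two steps follow the plan of \cite{KV,MXZ2} and use neither the sign of $\mu$ nor the threshold. In place of the frequency recurrence of those papers, we use a weak-type bound of the kind introduced by Y. Meyer \cite{Me} and M. Yamazaki \cite{Ya} for the Navier--Stokes equations. Let
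\[
\cT H(t)=-i\mu\int_t^\infty e^{i(t-s)\Delta^2}H(s)\,ds.
\]

\begin{lemma}\label{lem:weak}
If $q$ is sufficiently close to $\ts$ and $\frac1r=\frac1q+\frac4d$, then
\[
\|\cT H\|_{L^\infty_tL^{q,\infty}_x}\lesssim\|H\|_{L^\infty_tL^{r,\infty}_x}.
\]
\end{lemma}

\begin{proof}
At $(r,q)=(\frac{2d}{d+4},\ts)$ we have $\alpha=1$ and $\gamma=2$ in Lemma \ref{lem:disp}. So \eqref{disp} holds in a neighborhood of this point. Fix $q_1<q<q_2$ close to $q$. Real interpolation in $r$, with the target space fixed, gives
\[
\|e^{it\Delta^2}f\|_{q_j}\lesssim|t|^{-\alpha_j}\|f\|_{L^{r,\infty}},\qquad1-\alpha_j=\frac d4\Big(\frac1{q_j}-\frac1q\Big),
\]
so that $\alpha_1<1<\alpha_2$. Normalize $\|H\|_{L^\infty_tL^{r,\infty}_x}=1$ and split the integral at $s=t+\tau$. Then $\cT H(t)=h_1+h_2$ with $\|h_j\|_{q_j}\lesssim\tau^{1-\alpha_j}$, and both integrals converge absolutely. Given $\lambda>0$, choose $\tau=\lambda^{-4q/d}$. Chebyshev's inequality gives
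\[
|\{|\cT H(t)|>2\lambda\}|\lesssim\sum_{j=1,2}\lambda^{-q_j}\tau^{\frac d4(1-q_j/q)}=2\lambda^{-q}.\qedhere
\]
\end{proof}

\begin{proposition}[Integrability below the scaling exponent]\label{prop:breach}
We have $u\in L^\infty_tL^q_x$ for some $q\in[p,\ts)$.
\end{proposition}

\begin{proof}
For $\delta>0$ write $F(u)=Uu+H$, where $U=|u|^{p-1}1_{\{|u|\leq\delta\}}$ and $H=F(u)1_{\{|u|>\delta\}}$. Since $N(t)\geq1$ and $\cK$ is compact in $L^{\ts}$,
\[
\sup_t\|U(t)\|_{d/4}^{d/4}\leq\sup_{f\in\cK}\int_{|f|\leq\delta}|f|^{\ts}dx\to0\qquad\text{as }\delta\to0.
\]
Fix $q_0\in(p,\ts)$ to which Lemma \ref{lem:weak} applies. By that lemma and H\"older's inequality in weak spaces, we can choose $\delta$ so that the operator $\mathcal Sz=\cT(Uz)$ has norm at most $\frac12$ on both $L^\infty_tL^{\ts,\infty}_x$ and $L^\infty_tL^{q_0,\infty}_x$.

For $1\leq r\leq\frac{2d}{d+4}$ we have $\|H(t)\|_r^r\leq\delta^{pr-\ts}V(u(t))$. Hence $\cT H$ belongs to both spaces. By \eqref{duh}, $u=\cT H+\mathcal Su$, and so $u=\sum_{k\geq0}\mathcal S^k\cT H$ in the first space. The series also converges in the second space, so $u\in L^\infty_tL^{q_0,\infty}_x$. Interpolation gives $u\in L^\infty_tL^q_x$ for $q_0<q\leq\ts$.
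\end{proof}

\begin{proposition}\label{prop:first}
We have $\beta_*\leq\max\{2-2p,\,4-\frac d2\}$.
\end{proposition}

\begin{proof}
Suppose $u\in L^\infty_tL^q_x$ with $p\leq q<\ts$. Then $F(u)\in L^\infty_tL^r_x$ for $r=q/p\in[1,\frac{2d}{d+4})$, and $\gamma=d(\frac1r-\frac12)>2$. By \eqref{dd} and \eqref{dispN},
\[
\|P_Nu\|^2_{L^\infty_tL^2_x}\lesssim N^{2\gamma}\int_0^\infty\int_{-\infty}^0\langle N^4(t-s)\rangle^{-\gamma}ds\,dt\lesssim N^{2\gamma-8}.
\]
Therefore
\begin{equation}\label{gain}
\beta_*\leq4+\frac d2-\frac{dp}q.
\end{equation}
In particular, Proposition \ref{prop:breach} gives $\beta_*<2$.

Let $s_1=\frac d2-\frac dp<2$ and $s_*=\max\{\beta_*,0,s_1\}<2$. For $s_*<s<2$, Sobolev embedding lets us take $\frac dq=\frac d2-s$ in \eqref{gain}, which gives $\beta_*\leq2-p(2-s)$. Letting $s$ decrease to $s_*$, we find
\[
\beta_*\leq2-p(2-s_*)<s_*.
\]
Hence $s_*=\max\{0,s_1\}$. Since $2-p(2-s_1)=4-\frac d2$, the claim follows.
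\end{proof}

This proves Theorem \ref{thm:reg} for $d\geq8$. The remaining dimensions need the Morawetz estimate.

\begin{proposition}[Self-improvement]\label{prop:improve}
Let $5\leq d\leq7$ and suppose that $\beta_*\geq\frac12$. Then
\begin{equation}\label{improve}
2\beta_*\leq8-d-\frac{16}d\cdot\frac{d-2\beta_*}{d+2\beta_*}.
\end{equation}
\end{proposition}

\begin{proof}
Proposition \ref{prop:first} gives $\beta_*\leq4-\frac d2$. By Sobolev embedding,
\begin{equation}\label{Lq}
u\in L^\infty_tL^q_x\qquad\text{for }\tfrac d{d-4}<q\leq\ts.
\end{equation}
This range contains $p$, so $F(u)\in L^\infty_tL^1_x$. Fix $\theta\in(0,\frac4d)$ and $\beta\in(\beta_*,2)$, and put
\[
\kappa=\frac{4\beta-2}{d+2\beta},\qquad\lambda=\frac{d-2\beta}{d+2\beta}.
\]
The exponent $\kappa$ increases with $\beta$, and equals $\frac{7-d}4\leq\frac12$ at $\beta=4-\frac d2$. Since $\theta<\frac45$, we can take $\beta$ so close to $\beta_*$ that
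\begin{equation}\label{conv}
\theta\kappa<\tfrac12\leq\tfrac d2-2.
\end{equation}

\emph{Step 1: the time spent in a ball.} Let $I$ be an interval of large length $\tau$, and let $B$ be a ball of radius $\rho\geq\rho_0$. Apply \eqref{mor2} with $M=\tau^{-2/(d+2\beta)}$. For this choice, $M^{1-2\beta}=\tau M^{1+\frac d2-\beta}=\tau^\kappa$ and $M^{\frac d2-\beta}=\tau^{-\lambda}$. Hence
\[
\frac1\tau\int_I\int_B|u|^{\ts}dx\,dt\lesssim\rho\tau^{\kappa-1}+\tau^{-\lambda}.
\]
Define $q$ by $p=\theta\,\ts+(1-\theta)q$. Since $0<\theta<\frac4d$, this $q$ lies in the range \eqref{Lq}. H\"older's inequality, first in $x$ and then in $t$, gives
\[
\frac1\tau\int_I\int_B|F(u)|\,dx\,dt\lesssim\big(\rho\tau^{\kappa-1}+\tau^{-\lambda}\big)^\theta.
\]
Cover $\R^d$ by balls of radius $\rho$ with bounded overlap and sum. We obtain
\begin{equation}\label{density}
\sup_{y\in\R^d}\int_I\int\Big(1+\frac{|x-y|}\rho\Big)^{-d-1}|F(u(t,x))|\,dx\,dt\lesssim\tau\big(\rho\tau^{\kappa-1}+\tau^{-\lambda}\big)^\theta.
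\end{equation}

\emph{Step 2: the double Duhamel formula.} Let $N$ be small. For $\sigma=1,2,4,\dots$, let $D_\sigma$ be the contribution to \eqref{dd} of the region where $\sigma\leq\langle N^4(t-s)\rangle<2\sigma$. Put
\[
\tau=2\sigma N^{-4},\qquad\rho=\sigma/N.
\]
In this region $0\leq t\leq\tau$ and $-\tau\leq s\leq0$. By \eqref{kernel},
\[
D_\sigma\lesssim N^d\sigma^{-\frac d2}\int_{-\tau}^0\int|F(u(s,y))|\bigg(\int_0^\tau\int\Big(1+\frac{|x-y|}\rho\Big)^{-d-1}|F(u(t,x))|\,dx\,dt\bigg)dy\,ds.
\]
We bound the inner integral by \eqref{density}, and the outer one by $F(u)\in L^\infty_tL^1_x$. This gives
\[
D_\sigma\lesssim N^{d-8}\sigma^{2-\frac d2}\big(\sigma^\kappa N^{3-4\kappa}+N^{4\lambda}\big)^\theta.
\]
The sum over $\sigma$ converges by \eqref{conv}. All these bounds are uniform under time translation, so
\[
\|P_Nu\|^2_{L^\infty_tL^2_x}\lesssim N^{d-8+\theta\min\{3-4\kappa,\,4\lambda\}}.
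\]
This shows that $2\beta_*\leq8-d-\theta\min\{3-4\kappa,4\lambda\}$. Now let $\beta$ decrease to $\beta_*$ and $\theta$ increase to $\frac4d$. The difference
\[
3-4\kappa-4\lambda=\frac{8-d-2\beta}{d+2\beta}
\]
is nonnegative at $\beta=\beta_*$, so the minimum tends to $4\lambda$. This proves \eqref{improve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
It remains to treat $5\leq d\leq7$. Suppose $\beta_*\geq\frac12$ and put $b=2\beta_*$, so that $1\leq b\leq8-d$.

If $d=6$ or $d=7$, then $\frac{d-b}{d+b}\geq\frac{d-4}4$. So \eqref{improve} gives $b\leq8-d-\frac{4(d-4)}d\leq\frac23$, a contradiction.

If $d=5$, then \eqref{improve} reads $16(5-b)\leq5(3-b)(5+b)$, that is, $5b^2-6b+5\leq0$. No real number satisfies this. Hence $\beta_*<\frac12$ in all cases.
\end{proof}

Theorem \ref{thm:reg} gives $u\in L^\infty_t\dot H^{1/2}_x$, so the Morawetz estimate \eqref{mor1} is now available.

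\section{The low-to-high frequency cascade}

\begin{theorem}[No cascades]\label{thm:cascade}
The solution of Theorem \ref{thm:red} cannot be of type {\rm I}.
\end{theorem}

\begin{proof}
Suppose it is, and choose $t_n^\pm\to\pm\infty$ with $N(t_n^\pm)\to\infty$. Fix $L>0$. By \eqref{low}, $\|P_{\leq L}u(t_n^\pm)\|_{\dot H^2}\to0$. Interpolating with the $\dot H^s$ bound of Theorem \ref{thm:reg}, we get $\|P_{\leq L}u(t_n^\pm)\|_{\dot H^{1/2}}\to0$. On the other hand, $\|P_{>L}u(t)\|_{\dot H^{1/2}}\lesssim L^{-3/2}$ for all $t$. Since $L$ is arbitrary, $\|u(t_n^\pm)\|_{\dot H^{1/2}}\to0$. Applying \eqref{mor1} on $[t_n^-,t_n^+]$ and letting $n\to\infty$ gives
\[
\int_\R\int_{\R^d}\frac{|u(t,x)|^{\ts}}{\rho_0+|x|}\,dx\,dt=0.
\]
Thus $u=0$, which contradicts $0\notin\cK$.
\end{proof}

\section{Soliton-like solutions}

\begin{theorem}[No solitons]\label{thm:soliton}
The solution of Theorem \ref{thm:red} cannot be of type {\rm II}.
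\end{theorem}

\begin{proof}
Suppose it is. After a time translation, and after replacing $u(t)$ by $\overline{u(-t)}$ if necessary, we have $1\leq N(t)\lesssim1$ for $t\geq0$. The functions $u(t,\cdot+x(t))$, $t\geq0$, then lie in a compact subset of $\dot H^2\setminus\{0\}$. In particular, there is $R>0$ such that
\begin{equation}\label{conc}
\int_{|x-x(t)|\leq R}|u(t,x)|^{\ts}dx\gtrsim1\qquad(t\geq0).
\end{equation}

We claim that there are $\delta,C>0$ such that $|x(t)-x(t')|\leq C$ whenever $t,t'\geq0$ and $|t-t'|\leq\delta$. Otherwise there are $t_n,t_n'\geq0$ with $|t_n-t_n'|\to0$ and $|x(t_n)-x(t_n')|\to\infty$. Along a subsequence, $u(t_n,\cdot+x(t_n))$ has a nonzero limit in $\dot H^2$, while $u(t_n',\cdot+x(t_n))\rightharpoonup0$ by \eqref{weak}. But the equation gives $u_t\in L^\infty_t\dot H^{-2}_x$, so the difference of these two sequences tends to zero in $\dot H^{-2}$. This contradiction proves the claim.

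It follows that $|x(t)|\lesssim1+t$ for $t\geq0$. By \eqref{conc}, \eqref{mor1} and Theorem \ref{thm:reg},
\[
\log(1+T)\lesssim\int_0^T\int_{\R^d}\frac{|u(t,x)|^{\ts}}{\rho_0+|x|}\,dx\,dt\lesssim\|u\|^2_{L^\infty_t\dot H^{1/2}_x}<\infty
\]
for every $T>0$. This is impossible.
\end{proof}

Theorems \ref{thm:red}, \ref{thm:cascade} and \ref{thm:soliton} together prove Theorems \ref{thm:def} and \ref{thm:foc}.

\end{document}
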